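\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\adj}{adj}

\title{Crossing probabilities of the triangular Ising antiferromagnet\\
via the double Ising height function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spin clusters of the Ising antiferromagnet on the triangular lattice are expected to behave like critical percolation clusters. The model has no FKG inequality, and the box-crossing property was known only for small couplings. We prove it at every positive temperature. In particular all clusters are finite, and the loop $O(1)$ model has loops at all scales for every finite edge weight $x>1$, as predicted by Nienhuis. We first use a height function of the double Ising model, which still obeys a maximum principle under frustration, to prove a Poincar\'e inequality. We then show that in any finite-range spin system a Poincar\'e inequality implies a weak FKG inequality, and that this suffices for Russo--Seymour--Welsh theory.
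\end{abstract}

\section{Introduction}

The \emph{Ising model} on the triangular lattice $\TT$, with coupling constant $J\in\mathbb R$, gives $\sigma\in\{-1,1\}^{\TT}$ the formal weight $\exp(J\sum_{v\sim v'}\sigma_v\sigma_{v'})$. Its interfaces form the \emph{loop $O(1)$ model} on the hexagonal lattice, with edge weight $x=e^{-2J}$. The critical point is $J_c=\frac14\log3$, that is $x=1/\sqrt3$. Nienhuis' phase diagram \cite{Nie,PS} predicts that for every $J<J_c$ the interfaces look, at large scales, like those of critical percolation.

For $J\ge0$ the spins are positively associated, and crossing estimates follow from Russo--Seymour--Welsh (RSW) theory \cite{Tas,DGPS,KST}. Our subject is the \emph{antiferromagnet} $J<0$, where every face is frustrated and the FKG inequality fails. Outside a neighborhood of $J=0$, to our knowledge, it was not even known whether an infinite cluster exists.

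Color the $+1$ spins black and the $-1$ spins white. A \emph{black curve} is a curve drawn along edges of $\TT$ whose two endpoints are black. A random coloring has the \emph{box-crossing property} if for every $\rho>0$ there is $\kappa>0$ such that, for $n$ large, every $\rho n\times n$ rectangle contains a black curve joining its two sides of length $n$ with probability in $[\kappa,1-\kappa]$.

\begin{thm}\label{thm:main}
Let $-\infty<J<J_c$. The Ising model on $\TT$ has a unique Gibbs measure, and this measure has the box-crossing property. Moreover there is $\kappa>0$ such that, for $n$ large:
\begin{itemize}
\item the cluster of the origin reaches distance $n$ with probability at most $n^{-\kappa}$;
\item the annulus $\{n\le|z|\le4n\}$ contains an interface loop surrounding the origin with probability at least $\kappa$.
\end{itemize}
In particular, almost surely all clusters and interfaces are finite, and every vertex is surrounded by infinitely many loops. The same percolation statements hold for the XOR-Ising model, that is, for the product of two independent copies.
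\end{thm}

Boutillier and de Tili\`ere \cite{BdT} showed that two copies of a planar Ising model carry a height function on primal and dual vertices. It is the height function of a bipartite dimer model with weights $1/\cosh2J$ and $\tanh2J$. For $J<0$ the second weight is negative, so there is no dimer measure. An analogous height function makes sense for null vectors of the Kasteleyn matrix, and we use this analogue to control all boundary conditions at once.

\begin{center}\textbf{Outline}\end{center}

\textbf{Sections~\ref{sec:height} and~\ref{sec:strip}}. We define the height function and show that it has no local maximum, whatever the sign of $J$. Combined with a Fourier computation, this bounds the interaction that a wide strip induces between two of its boundary spins, uniformly in the other boundary spins; see Proposition~\ref{prop:strip}.

\textbf{Section~\ref{sec:gap}}. A measure satisfies the \emph{Poincar\'e inequality} if there is $K$ such that, for all local functions $f$,
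\begin{equation}\label{eq:poincare}
\Var f\le K\sum_{v\in\TT}\EE\bigl[\Var\bigl(f\mid(\sigma_w)_{w\ne v}\bigr)\bigr].
\end{equation}
From the strip estimate we deduce the following.

\begin{thm}\label{thm:gap}
For $-\infty<J<J_c$, the Ising model on $\TT$ has a unique Gibbs measure, and it satisfies \eqref{eq:poincare}.
\end{thm}

\textbf{Section~\ref{sec:fkg}}. The rest of the paper is not specific to the Ising model. A \emph{finite-range model} has spins in a finite, totally ordered set $\Sigma$ and formal weight $\prod_DF_D(\sigma_D)$. Here $D$ ranges over subsets of $\TT$ of bounded diameter, and the functions $\log F_D$ are uniformly bounded.

\begin{thm}[Weak FKG inequality]\label{thm:fkg}
Let $\PP$ be a Gibbs measure of a finite-range model that satisfies \eqref{eq:poincare}. There are $K,\kappa>0$ such that all increasing local events $A_1,\dots,A_n$ of positive probability satisfy
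\begin{equation}\label{eq:fkg}
\PP[A_1\cap\dots\cap A_n]\ge\exp\Bigl(-K\sum_{i=1}^n\frac1{\PP[A_i]}\Bigr),
\end{equation}
and all local events $A,B$ with supports at distance $r$ satisfy
\begin{equation}\label{eq:mixing}
\bigl|\PP[A\cap B]-\PP[A]\,\PP[B]\bigr|\le Ke^{-\kappa r}.
\end{equation}
\end{thm}

\textbf{Section~\ref{sec:rsw}}. We run an RSW argument with \eqref{eq:fkg} in place of the FKG inequality.

\begin{thm}\label{thm:rsw}
Let $\PP$ be as in Theorem~\ref{thm:fkg}, and color each vertex by a fixed map $\Sigma\to\{\text{black},\text{white}\}$. If the law of the coloring is invariant under the symmetries of $\TT$ and under the exchange of colors, then it has all the percolation properties listed in Theorem~\ref{thm:main}.
\end{thm}

Theorem~\ref{thm:main} follows from Theorems~\ref{thm:gap} and~\ref{thm:rsw}. For the XOR-Ising model, take $\Sigma=\{-1,1\}^2$ and note that \eqref{eq:poincare} passes to products.

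\begin{rem}
The closest earlier results are the following. Beffara and Gayet \cite{BG} proved the box-crossing property for $J<0$ close enough to $0$, by a perturbative argument. Crawford, Glazman, Harel and Peled \cite{CGHP} showed that for $1<x\le\sqrt3$ a finite domain contains a loop of macroscopic diameter with positive probability. This does not give crossing estimates or exclude an infinite interface. For Gaussian fields without FKG, Muirhead, Rivera and Vanneuville \cite{MRV} located the phase transition, leaving open the behavior at the critical level.

The free energy and the two-point function of the antiferromagnet are classical \cite{Wan,Ste}. We need estimates that are uniform in the boundary condition, so we prove Theorem~\ref{thm:gap} in full.

Several tools come from elsewhere. The linear relations of Section~\ref{sec:height} are those of the order-disorder variables of Kadanoff and Ceva \cite{KC}; their link with bipartite dimers is in \cite{Dub}. For ferromagnets, the height function of a solution is Smirnov's primitive of the squared fermionic observable \cite{Smi}, and its maximum principle can be found in \cite{Che}. Lemma~\ref{lem:positive} is a positive commutator estimate in the sense of Mourre. Mixtures of product measures were used for functional inequalities in \cite{BB}. Lemma~\ref{lem:nash} is a weak form of reverse hypercontractivity \cite{MOS}, proved by Nash's method \cite{Nash}. The induction over scales in Section~\ref{sec:rsw} follows Tassion \cite{Tas}.

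We do not treat the case $J=-\infty$, and we prove nothing about conformal invariance.
\end{rem}

Throughout, $K$ and $\kappa$ denote positive constants that depend only on the model and may change from line to line.

\section{Height function of the double Ising model}\label{sec:height}

Until the end of Section~\ref{sec:gap} we fix $J<J_c$ with $J\ne0$; for $J=0$, Theorem~\ref{thm:gap} is the Efron--Stein inequality. We set $C=\cosh2J$ and $S=\sinh2J$. The vertex $j+ye^{i\pi/3}$ is written $(j,y)$; it lies in \emph{column} $j$ and \emph{row} $y$. The triangles between rows $y$ and $y+1$ are
\[
\Delta_{j,y}=\{(j,y),(j+1,y),(j,y+1)\},\qquad
\nabla_{j,y}=\{(j,y),(j-1,y+1),(j,y+1)\}.
\]

\subsection{Solutions and their heights}

A \emph{domain} is a parallelogram, a horizontal strip or a horizontal half-plane made of triangles. A \emph{corner} is a pair $(v,t)$, where $t$ is a triangle of the domain and $v$ is one of its vertices.

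\begin{defi}
A real function $X$ on corners is a \emph{solution} if, whenever two triangles $t,t'$ of the domain share an edge $vv'$,
\begin{equation}\label{eq:prop}
X(v,t')=\eta\bigl(CX(v,t)-SX(v',t)\bigr),\qquad X(v',t')=CX(v',t)-SX(v,t).
\end{equation}
For a slanted edge, $t$ is on the left and $\eta=1$. For a horizontal edge, $t$ is below, $v$ is the left endpoint and $\eta=-1$.
\end{defi}

Since $C^2-S^2=1$, a solution satisfies $X(v,t)^2-X(v',t)^2=X(v,t')^2-X(v',t')^2$. Hence there is a function $H$ on vertices and triangles, unique up to an additive constant, such that
\[
H(v)-H(t)=X(v,t)^2.
\]
We call it the \emph{height function} of $X$.

\begin{rem}
Corners are the external edges of the bipartite graph $G^Q$ of \cite{BdT}. After division by $C$, the equations \eqref{eq:prop} are three-term relations whose coefficients are, up to sign, the dimer weights $1$, $1/\cosh2J$ and $\tanh2J$. The free-fermion condition on these weights makes $X^2$ a divergence-free flow through the external edges, and $H$ is built from this flow as the dimer height function is built from the dimer flow. For the solution $X_\omega$ below, $X_\omega^2$ is a correlation of the XOR-spin in the double Ising model.
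\end{rem}

\begin{lem}[Maximum principle]\label{lem:max}
Suppose that $H(v')\le H(v)$ for all vertices $v'$ of the domain adjacent to the vertex $v$.
\begin{itemize}
\item If $X$ vanishes at one corner of $v$, then it vanishes at all corners of $v$.
\item If $v$ is not on the boundary, then $H(v')=H(v)$ for all these $v'$.
\end{itemize}
\end{lem}

\begin{proof}
The assumption says that $|X(v',t)|\le|X(v,t)|$ whenever $t$ contains $v$ and $v'$. Since $|S|<C$, by \eqref{eq:prop} the sign of $X(v,\cdot)$, taken in $\{-1,0,1\}$, is preserved across each edge at $v$. The only exception is the horizontal edge going to the right, across which it is reversed. This gives the first point. If we can turn once around $v$, the sign equals its opposite. Then $X$ vanishes on all triangles containing $v$, which gives the second point.
\end{proof}

\subsection{Solutions coming from the Ising model}

Let $d\ge2$, and freeze the spins on rows $0$ and $d$ to a configuration $\omega$. The Ising model in the strip $\{0\le y\le d\}$ is one-dimensional, so it has a unique Gibbs measure $\langle\cdot\rangle_\omega$. This measure is continuous in $\omega$, and it is the limit of the measures in the parallelograms $\{|j|\le L\}$ with arbitrary frozen sides. We write $\omega^w$ for $\omega$ with the spin at $w$ flipped.

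For a finite set $\gamma$ of edges, let $\mu_\gamma=\prod_{vv'\in\gamma}e^{-2J\sigma_v\sigma_{v'}}$. If $t$ is a triangle between rows $y$ and $y+1$, consider the dual path $\Delta_{0,0},\nabla_{1,0},\Delta_{0,1},\nabla_{1,1},\dots,\Delta_{0,y}$, continued horizontally to $t$. Let $\gamma_t$ be the set of edges that it crosses. Define
\begin{equation}\label{eq:Xomega}
X_\omega(v,t)=\pm\langle\sigma_v\mu_{\gamma_t}\rangle_\omega,
\end{equation}
with the minus sign exactly when $v=(j,y)$ for some $j\le0$.

\begin{lem}\label{lem:ising}
The function $X_\omega$ is a solution, and its height function can be normalized to vanish on both boundary rows. If $w$ is a boundary vertex, the height function of $X_\omega-X_{\omega^w}$ can be normalized to vanish on both boundary rows except at $w$.
\end{lem}

\begin{proof}
If $e=vv'\notin\gamma$, then $\sigma_v\mu_{\gamma\cup e}=C\sigma_v\mu_\gamma-S\sigma_{v'}\mu_\gamma$. This is \eqref{eq:prop} for the slanted edges to the right of $\Delta_{0,y}$. To its left the roles of $t$ and $t'$ are exchanged. This replaces $S$ by $-S$, and the sign in \eqref{eq:Xomega} restores it.

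Let now $e$ join $(j,y+1)$ to $(j+1,y+1)$. The sets $\gamma_t\cup e$ and $\gamma_{t'}$ differ by the edge boundary of a set $U$ of vertices of row $y+1$. It consists of columns $1,\dots,j$ if $j\ge0$, and of columns $j+1,\dots,0$ if $j<0$. Flipping the spins of $U$ exchanges the two correlations, with a minus sign if the inserted spin lies in $U$. With the signs of \eqref{eq:Xomega}, we get a factor $-1$ at the left endpoint and $+1$ at the right one, as required.

The same proof works in a parallelogram with frozen boundary. There $|X_\omega(v,t)|=\langle\mu_{\gamma_t}\rangle_\omega$ for every boundary vertex $v$ of $t$, so the height is constant along the boundary. Likewise, $|(X_\omega-X_{\omega^w})(v,t)|$ is the same for all boundary vertices $v\ne w$ of $t$, and the boundary minus $w$ is connected. We conclude by letting $L\to\infty$.
\end{proof}

\begin{lem}\label{lem:dense}
For $\omega$ in a dense set, $X_\omega$ and each $X_{\omega^w}$ are bounded.
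\end{lem}

\begin{proof}
Consider the configurations $\omega=(\tau,\tau')$ such that, for some $N$, the bottom row satisfies $\tau_{j+N}=-\tau_j$ and the top row satisfies $\tau'_{j+N}=\tau'_j$. They are dense in the product topology.

We have $|X_\omega(v,t)|\le\langle\mu_{\gamma_t}\rangle_\omega$, and by spin flips this expectation is the same for all dual paths from $\Delta_{0,0}$ to $t$. Up to a factor $K^d$ we may therefore take $t=\Delta_{j,0}$, say with $j\ge1$. The expectation is then the factor by which the partition function changes when $\tau_1,\dots,\tau_j$ are flipped. Let $Z_I$ be the partition function of the columns in $I$, with free ends. Removing the edges between columns $1,\dots,j$ and the rest, we bound this factor by
\[
K^d\,\frac{Z_{[1,j]}(-\tau,\tau')}{Z_{[1,j]}(\tau,\tau')}
=K^d\,\frac{Z_{[N+1,N+j]}(\tau,\tau')}{Z_{[1,j]}(\tau,\tau')}\le K^{dN},
\]
uniformly in $j$. Flipping $w$ changes $\langle\mu_{\gamma_t}\rangle_\omega$ by a bounded factor.
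\end{proof}

\section{Boundary interactions in a strip}\label{sec:strip}

We split a solution in the strip into a part attached to the bottom row and a part attached to the top row. The height function then controls the size of both.

\subsection{Fourier decomposition}

Given a solution, let $p_y(j)$ and $q_y(j)$ be its values on $\Delta_{j,y}$ at $(j,y)$ and $(j+1,y)$, and set $u_y=(p_y,q_y)$. On the top row of the domain, $u_y$ is defined by applying \eqref{eq:prop} to the boundary edges.

Fix $y$. Let $r(j)$ be the third value on $\Delta_{j,y}$, and let $p'(j),q'(j),r'(j)$ be the values on $\nabla_{j,y}$ at its left, right and bottom vertices. With the shift $(zf)(j)=f(j+1)$, the equations \eqref{eq:prop} read
\[
p_y=Cr'-Sq',\quad r=Cq'-Sr',\quad zr'=Cq_y-Sr,\quad zp'=Cr-Sq_y,\quad u_{y+1}=zE\binom{p'}{q'},
\]
where $E$ is the first of the two matrices
\[
E=\begin{pmatrix}-C&S\\-S&C\end{pmatrix},\qquad
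Q=\begin{pmatrix}-C^2&z^{-1}-S^2\\S^2-z&C^2\end{pmatrix}.
\]
As $E^2=I$, the values $p',q',r,r'$ are local linear functions of $u_y$ and $u_{y+1}$. Eliminating $r$ and $r'$ gives $S(1+z)\binom{p'}{q'}=Qu_y$ and $S(1+z)u_y=zQ\binom{p'}{q'}$. Put $M=EQ$, so that $\adj M=QE$. Then
\begin{equation}\label{eq:transfer}
S(1+z^{-1})\,u_{y+1}=Mu_y,\qquad S(1+z)\,u_y=(\adj M)\,u_{y+1},
\end{equation}
where
\[
M=\begin{pmatrix}C^3+S^3-Sz&C(g-z^{-1})\\C(g-z)&C^3+S^3-Sz^{-1}\end{pmatrix},
\qquad g=S(C+S)=\frac{e^{4J}-1}2.
\]
The assumption $J<J_c$ is used only through the inequality $|g|<1$.

For $z=e^{ik}$ we have $\det M=S^2|1+z|^2$, and the eigenvalues of $M$ are
\[
\nu_\pm=C^3+S^3-S\cos k\pm\sqrt{C^2|z-g|^2-S^2\sin^2k}.
\]
They are real and distinct, because $|z-g|\ge|\sin k|$, $z\ne g$ and $C>|S|$. Their product is nonnegative, so the trace never vanishes. The trace has positive mean over $k$, hence $0\le\nu_-<\nu_+$. Let $\psi(k)=\arg(e^{ik}-g)$ and
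\[
\varphi_\pm=\psi\pm\arcsin\bigl(\tfrac SC\sin\psi\bigr).
\]
Using $\sin k=|z-g|\sin\psi$, one checks that $(1,\mp e^{i\varphi_\pm})$ is an eigenvector for $\nu_\pm$. Since $|g|<1$ we have $\psi'>0$, and therefore
\begin{equation}\label{eq:monotone}
\varphi_\pm'=\psi'\,\Bigl(1\pm\frac{S\cos\psi}{\sqrt{1+S^2\cos^2\psi}}\Bigr)>0.
\end{equation}
Let $O_\pm$ be the convolution operator with symbol $\mp e^{i\varphi_\pm}$. Its kernel is real and decays exponentially.

\begin{lem}\label{lem:decomp}
There is $m>0$ with the following property. To each real sequence $f$ with $f(j)=O(e^{m|j|/2})$ correspond a solution $X_f^-$ on $\{y\ge0\}$ with $u_0=(f,O_-f)$, and a solution $X_f^+$ on $\{y\le d\}$ with $u_d=(f,O_+f)$. They are given by convolutions of $f$, and in column $j$, at $n$ rows from the boundary,
\begin{equation}\label{eq:decay}
|X_f^\pm|\le Ke^{-mn}\sum_ie^{-m|i-j|}|f(i)|.
\end{equation}
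Every bounded solution in the strip can be written $X=X^-_{f^-}+X^+_{f^+}$, where $f^\pm$ are bounded and linear in $X$.
\end{lem}

\begin{proof}
Let $\Lambda_\mp=S(1+z^{\pm1})/\nu_+$, so that $|\Lambda_\pm|^2=\nu_-/\nu_+<1$. Define $X_f^-$ by $u_y=\Lambda_-^y(f,O_-f)$, and $X_f^+$ by $u_y=\Lambda_+^{d-y}(f,O_+f)$. For $z\ne-1$ the elimination above can be reversed, so the symbols satisfy all the equations. By continuity they also do at $z=-1$. If $m$ is small, all symbols are analytic on $\{|\operatorname{Im}k|\le m\}$ and $|\Lambda_\pm|\le e^{-m}$ there. This gives \eqref{eq:decay}.

For a bounded solution, split $u_y=u_y^-+u_y^+$ with the spectral projections of $M$. By \eqref{eq:transfer}, $u_{y+1}^-=\Lambda_-u_y^-$ and $u_y^+=\Lambda_+u_{y+1}^+$. We take for $f^-$ and $f^+$ the first coordinates of $u_0^-$ and $u_d^+$.
\end{proof}

\subsection{Half-plane estimates}

Normalize the height function of $X_f^\pm$ to tend to $0$ along each column, and let $h_f^\pm(j)$ be its value at the boundary vertex of column $j$. By \eqref{eq:decay},
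\begin{equation}\label{eq:kernel}
h_f^\pm(j)=\sum_{a,b}\theta^\pm(a-j,b-j)f(a)f(b),\qquad|\theta^\pm(a,b)|\le Ke^{-m(|a|+|b|)}.
\end{equation}
Moreover $h_f^\pm(j+1)-h_f^\pm(j)=(O_\pm f)(j)^2-f(j)^2$. For $0<\varepsilon\le m$ and $n\in\ZZ$, put
\[
\rho_n(j)=e^{-\varepsilon|j-n|},\qquad\|f\|_n^2=\sum_j\rho_n(j)f(j)^2.
\]

\begin{lem}\label{lem:positive}
If $\varepsilon$ is small enough, then whenever $\|f\|_n<\infty$,
\[
\kappa\|f\|_n^2\le\sum_j\rho_n(j)h_f^\pm(j)\le K\|f\|_n^2.
\]
\end{lem}

\begin{proof}
The upper bound follows from \eqref{eq:kernel}. If $f$ has finite support, summation by parts and Parseval's formula give, with $\hat f(k)=\sum_jf(j)e^{-ikj}$,
\[
\sum_jh_f^\pm(j)=\sum_jj\bigl(f(j)^2-(O_\pm f)(j)^2\bigr)=\int_0^{2\pi}\varphi_\pm'(k)\,|\hat f(k)|^2\,\frac{dk}{2\pi}.
\]
The equality of the outer terms extends to $f\in\ell^2$. We apply it to $\sqrt{\rho_n}f$, for which the right side is at least $\kappa\|f\|_n^2$ by \eqref{eq:monotone}. Now
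\[
\bigl|\rho_n(j)-\sqrt{\rho_n(a)\rho_n(b)}\bigr|\le\bigl(e^{\varepsilon(|a-j|+|b-j|)/2}-1\bigr)\sqrt{\rho_n(a)\rho_n(b)}.
\]
So by \eqref{eq:kernel} the left side differs from $\sum_j\rho_n(j)h_f^\pm(j)$ by at most $K\varepsilon\|f\|_n^2$.
\end{proof}

We fix such an $\varepsilon$. The next lemma is where the maximum principle enters.

\begin{lem}\label{lem:half}
Whenever $\|f\|_0<\infty$,
\[
\|f\|_0^2\le K\Bigl(f(0)^2+\sum_j\rho_0(j)\,\bigl|h_f^-(j+1)-h_f^-(j)\bigr|\Bigr).
\]
\end{lem}

\begin{proof}
Suppose not. Take sequences $f_i$ with $\|f_i\|_0=1$ for which the bracket tends to $0$. By telescoping, $\sum_j\rho_0(j)|h^-_{f_i}(j)-h^-_{f_i}(0)|\to0$. Lemma~\ref{lem:positive} then gives $\liminf h^-_{f_i}(0)>0$. Since $|f_i(j)|\le e^{\varepsilon|j|/2}$, a subsequence converges pointwise to some $f$ with $\|f\|_0\le1$, and the heights converge by \eqref{eq:kernel}. Thus $f(0)=0$, and $h_f^-$ is equal to a constant $h_0>0$.

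By Lemma~\ref{lem:positive}, $\|f\|_n$ is bounded in $n$, so $f$ is bounded. Hence the height function $H$ of $X_f^-$ is bounded, and it tends to $0$ uniformly as $y\to\infty$.

We claim that $H\le h_0$ on all vertices. Otherwise the supremum of $H$ over vertices is approached within finitely many rows. Translating $f$ and taking a limit, we obtain a solution with boundary height $h_0$ whose height attains a larger maximum at some vertex. By the second point of Lemma~\ref{lem:max} this maximum propagates to row $0$, which is absurd.

The first point of Lemma~\ref{lem:max} therefore applies at every vertex of row $0$. It shows that $q_0(j-1)=0$ if and only if $p_0(j)=0$. Also $|q_0(j)|=|p_0(j)|$, since the height is constant on row $0$. Starting from $p_0(0)=0$ we get $f=0$, which contradicts $h_0>0$.
\end{proof}

\subsection{The strip estimate}

If $x$ is a boundary vertex of the strip, with neighbors $x',x''$ in the interior, let
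\[
R_x(\omega)=\bigl\langle e^{-2J\omega_x(\sigma_{x'}+\sigma_{x''})}\bigr\rangle_\omega\in[e^{-4|J|},e^{4|J|}].
\]
This is the factor by which the partition function of the strip changes when $x$ is flipped, not counting the edges inside the boundary rows.

\begin{prop}\label{prop:strip}
There are $K,\kappa,d_0$ such that, for all $d\ge d_0$, all $\omega$ and $x=(1,0)$,
\[
|R_x(\omega)-R_x(\omega^w)|\le
\begin{cases}
Ke^{-\kappa|j|}&\text{if }w=(j,0),\\
Ke^{-\kappa(|j|+d)}&\text{if }w=(j,d).
\end{cases}
\]
\end{prop}

\begin{proof}
By continuity we may take $\omega$ in the dense set of Lemma~\ref{lem:dense}. Since $R_x$ is bounded, we may assume $w\notin\{(0,0),(1,0)\}$. The constants below do not depend on $d$ or $\omega$.

\emph{Step 1: any bounded solution.} Let $X=X^-_{f^-}+X^+_{f^+}$ have height function $H$. Write $h^\pm=h^\pm_{f^\pm}$ and $\delta=e^{-md/2}$, and set
\begin{gather*}
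G(j)=-H(j,\lfloor d/2\rfloor),\qquad
\ell_j=\sum_ie^{-m|i-j|}\bigl(|f^-(i)|+|f^+(i)|\bigr),\qquad
N_n^2=\|f^-\|_n^2+\|f^+\|_n^2,\\
B_n^-=\sum_j\rho_n(j)|H(j,0)|,\qquad B_n=B_n^-+\sum_j\rho_n(j)|H(j,d)|.
\end{gather*}
Note that $\sum_j\rho_n(j)\ell_j^2\le KN_n^2$. Summing height increments along half a column and using \eqref{eq:decay}, we get
\begin{equation}\label{eq:heights}
\begin{gathered}
h^-(j)=H(j,0)+G(j)+O(\delta\ell_j^2),\qquad h^+(j)=H(j,d)+G(j)+O(\delta\ell_j^2),\\
G(j+1)-G(j)=O(\delta\ell_j^2).
\end{gathered}
\end{equation}
The last relation implies $\sum_j\rho_n(j)|G(j)-G(n)|\le K\delta N_n^2$. We sum the first two against $\rho_n$ and apply Lemma~\ref{lem:positive}:
\[
\|f^\pm\|_n^2\le K\bigl(|G(n)|+B_n+\delta N_n^2\bigr),\qquad
|G(n)|\le K\bigl(\|f^-\|_n^2+B_n+\delta N_n^2\bigr).
\]
Moreover $p_0(j)=f^-(j)+O(\delta\ell_j)$, so Lemma~\ref{lem:half} and \eqref{eq:heights} give
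\begin{equation}\label{eq:bottom}
\|f^-\|_0^2\le K\bigl(p_0(0)^2+B_0^-+\delta N_0^2\bigr).
\end{equation}
For $d$ large the terms in $\delta$ can be absorbed, and we obtain
\begin{equation}\label{eq:absorbed}
N_n^2\le K\bigl(|G(n)|+B_n\bigr),\qquad N_0^2+|G(0)|\le K\bigl(p_0(0)^2+B_0\bigr).
\end{equation}

\emph{Step 2: the solutions $X_\omega$ and $X_{\omega^w}$.} Here $|p_0(0)|=1$, and $B_n=0$ by Lemma~\ref{lem:ising}. By \eqref{eq:absorbed} and \eqref{eq:heights}, $|G(0)|\le K$ and $|G(n\pm1)-G(n)|\le K\delta|G(n)|$. Hence, for $d$ large,
\begin{equation}\label{eq:slow}
N_n^2\le Ke^{\varepsilon|n|/2}.
\end{equation}

\emph{Step 3: the solution $X_\omega-X_{\omega^w}$.} By linearity it also satisfies \eqref{eq:slow}. Furthermore
\[
p_0(0)=0,\qquad|p_0(1)|=|R_x(\omega)-R_x(\omega^w)|.
\]
By Lemma~\ref{lem:ising} its height vanishes on the boundary except at $w$, where $|H(w)|\le KN_j^2\le Ke^{\varepsilon|j|/2}$. Thus $B_0\le Ke^{-\varepsilon|j|/2}$, and \eqref{eq:absorbed} gives $p_0(1)^2\le KN_0^2\le Ke^{-\varepsilon|j|/2}$. If $w$ is on the top row, then $B_0^-=0$, and \eqref{eq:bottom} improves this to $p_0(1)^2\le K\delta N_0^2$.
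\end{proof}

By translation and rotation by $\pi$, the analogous bounds hold for every boundary vertex $x$.

\section{Uniqueness and the Poincar\'e inequality}\label{sec:gap}

We now prove Theorem~\ref{thm:gap} by integrating out all rows but one in every $d$. We write $\osc_wf$ for the largest change of $f$ when only the coordinate $w$ is modified, and $[f]=\sum_w\osc_wf$. If $f$ is continuous, then $\sup f-\inf f\le[f]$.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $\PP$ be any Gibbs measure. Call row $y$ \emph{even} if $y\in2d\ZZ$, and \emph{odd} if $y\in d+2d\ZZ$. Given these rows, the strips between them are independent, with laws $\langle\cdot\rangle_\omega$. Hence, in the joint law of the even and odd rows, flipping the spin at $x$ has Radon--Nikodym derivative $e^{\lambda_x}$, where
\[
\lambda_x=-2J\sigma_x(\sigma_{x-1}+\sigma_{x+1})+\log R_x^{\mathrm{above}}+\log R_x^{\mathrm{below}}.
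\]
This function is continuous and bounded by $12|J|$. It depends only on the row of $x$ and on the two rows at distance $d$. By Proposition~\ref{prop:strip},
\[
\osc_w\lambda_x\le Ke^{-\kappa|x-w|}\ \text{ for $w$ in the row of }x,\qquad
\sum_{w\text{ in other rows}}\osc_w\lambda_x\le Ke^{-\kappa d}.
\]
The $\lambda_x$ are limits of log-ratios of partition functions, so they are consistent. By compactness and Lemma~\ref{lem:1d}, each configuration of the odd rows thus determines a unique law for each even row. Under $\PP$, given the odd rows, the even rows are independent with these laws.

Let $T$ be the corresponding operator, which sends functions of the even rows to functions of the odd rows. Let $T'$ be the operator with parities exchanged. Both preserve continuity, and neither depends on $\PP$. Changing one row at a time, Lemma~\ref{lem:1d} gives
\[
\osc_wTf\le\sum_{x,x'\text{ in the same even row}}\Gamma(x-x')\,\osc_w\lambda_x\;\osc_{x'}f,
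\]
where $\Gamma$ is summable and independent of $d$. We fix $d$ so large that $[Tf]\le\frac12[f]$, and likewise for $T'$.

For local $f$, the functions $(T'T)^nf$ then converge uniformly, at rate $4^{-n}$, to a constant. This constant must be $\EE f$. So the law of the even rows does not depend on $\PP$, and the Gibbs measure is unique.

In $L^2(\PP)$ the operator $T'$ is the adjoint of $T$. By the spectral theorem, the above rate of convergence on a dense set shows that $T$ has norm at most $\frac12$ on centered functions. Let $P_e$ and $P_o$ be the conditional expectations given the even and the odd rows. For every centered $f\in L^2(\PP)$,
\begin{equation}\label{eq:twoproj}
\tfrac12\|f\|_{L^2}\le\|f-P_oP_ef\|_{L^2}\le\|f-P_of\|_{L^2}+\|f-P_ef\|_{L^2}.
\end{equation}

Given the even rows, or given the odd rows, $\PP$ is a product over strips of height $2d$. Since \eqref{eq:poincare} passes to products, it remains to prove it for one such strip, uniformly in its boundary condition. We repeat the argument with columns spaced by $L$ in place of rows. The columns of the strip form a Markov chain with transition probabilities bounded below. So, given the odd columns, the even ones are independent. For $L$ large, the law of each changes by at most $\frac14$ in total variation when a neighboring odd column is modified. Treating columns as coordinates, we again get $[Tf]\le\frac12[f]$, and hence \eqref{eq:twoproj}. We are left with products of boxes of bounded size, in which all configurations have probability bounded below. These satisfy \eqref{eq:poincare}.
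\end{proof}

\section{A weak FKG inequality}\label{sec:fkg}

Here $\PP$ is as in Theorem~\ref{thm:fkg}. We construct a noisy observation $Y$ of $\sigma$, given which the spins are independent. We then show that observing $Y$ rarely makes an event much less likely.

\subsection{A mixture of product measures}

For $\alpha>0$, write
\[
F_D(\sigma_D)=\sum_{y\in\Sigma^D}c_D(y)\prod_{v\in D}\bigl(\alpha+\mathbf 1_{\sigma_v=y_v}\bigr).
\]
The matrix of this linear system tends to the identity as $\alpha\to0$. We can thus fix $\alpha$ such that all the $c_D(y)$ are bounded below by a positive constant. Given $\sigma$, let the variables $Y_D\in\Sigma^D$ be independent, with laws
\[
q_D(y\mid\sigma)=\frac{c_D(y)}{F_D(\sigma_D)}\prod_{v\in D}\bigl(\alpha+\mathbf 1_{\sigma_v=y_v}\bigr)\ge\kappa.
\]
Condition on $Y=(Y_D)$ and on the spins outside a finite set. The factors $F_D$ cancel, so the remaining spins are independent, with laws that depend only on $Y$. Therefore, \emph{given $Y$, the spins are independent, and the law of $\sigma_v$ depends only on $(Y_D)_{D\ni v}$.}

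Fix $t_0>0$ so small that
\[
q_D^t=e^{-t}q_D+(1-e^{-t})\,|\Sigma|^{-|D|}
\]
is still uniformly bounded below for $t\in[-t_0,0]$. Fix a finite family $\mathcal D$ of sets $D$, and let $Y^t=(Y_D^t)_{D\in\mathcal D}$ be sampled with the kernels $q_D^t$. Denote its law by $p_t$. Write $y'\sim_Dy$ if $y$ and $y'$ agree except possibly in coordinate $D$, and set
\[
\cE_t(\phi)=\sum_{D\in\mathcal D}\sum_y\sum_{y'\sim_Dy}p_t(y)\bigl(\phi(y)-\phi(y')\bigr)^2.
\]
No constant below depends on $\mathcal D$ or on $t\in[-t_0,0]$.

\begin{lem}\label{lem:Ypoincare}
For every function $\phi$, we have $\Var\phi(Y^t)\le K\cE_t(\phi)$.
\end{lem}

\begin{proof}
By the Efron--Stein inequality, $\EE\Var(\phi(Y^t)\mid\sigma)\le K\cE_t(\phi)$. It remains to bound the variance of the local function $f(\sigma)=\EE[\phi(Y^t)\mid\sigma]$.

Changing $\sigma_v$ affects only the laws of the boundedly many coordinates $D\ni v$. So the square of the resulting change of $f$ is at most the conditional expectation, given $\sigma$, of the squared oscillation of $\phi$ in these coordinates. All values of these coordinates have conditional probability bounded below. Hence this is at most
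\[
K\sum_{D\ni v}\EE\Bigl[\sum_{y'\sim_DY^t}\bigl(\phi(Y^t)-\phi(y')\bigr)^2\Bigm|\sigma\Bigr].
\]
Summing over $v$ and using \eqref{eq:poincare} gives $\Var f\le K\cE_t(\phi)$.
\end{proof}

\begin{lem}\label{lem:nash}
There are $K$ and $\vartheta<1$ such that, for every local function $f$ and every local event $A$ of positive probability,
\[
\Var\EE[f\mid Y]\le\vartheta^2\Var f,\qquad\EE\log\PP[A\mid Y]\ge-\frac K{\PP[A]}.
\]
\end{lem}

\begin{proof}
By martingale convergence and Fatou's lemma, it suffices to prove these bounds with $Y^0$ in place of $Y$. Let $u_t(y)=\EE[f\mid Y^t=y]$. Both $p_t$ and $p_tu_t$ solve the equation
\[
\partial_tp(y)=\sum_{D\in\mathcal D}|\Sigma|^{-|D|}\sum_{y'\sim_Dy}\bigl(p(y')-p(y)\bigr).
\]
Hence, for smooth $\Phi$, writing $u=u_t(y)$ and $u'=u_t(y')$,
\begin{equation}\label{eq:bregman}
\frac d{dt}\EE\,\Phi(u_t(Y^t))=-\sum_{D\in\mathcal D}|\Sigma|^{-|D|}\sum_y\sum_{y'\sim_Dy}p_t(y)\bigl(\Phi(u)-\Phi(u')-\Phi'(u')(u-u')\bigr).
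\end{equation}
Take $\Phi(u)=u^2$. By Lemma~\ref{lem:Ypoincare}, $\frac d{dt}\Var u_t(Y^t)\le-\kappa\Var u_t(Y^t)$. Integrating over $[-t_0,0]$ gives the first bound.

Now take $f=\mathbf 1_A$ and $\Phi=-\log$. Put $a=\PP[A]$ and $L(t)=\EE\log u_t(Y^t)$. Since the kernels $q_D^t$ are bounded below, the ratio $r=u/u'$ is bounded above and below. The bracket in \eqref{eq:bregman} is thus $r-1-\log r\ge\kappa(\log r)^2$, and Lemma~\ref{lem:Ypoincare} gives
\[
L'(t)\ge\kappa\Var\log u_t(Y^t).
\]
The variable $u_t(Y^t)$ is at most $1$ and has mean $a$. So it is at least $a/2$ with probability at least $a/2$. If $W(t)=\log(a/2)-L(t)$ is positive, it follows that $W'(t)\le-\kappa aW(t)^2$.

The function $W$ is nonincreasing. If $W(0)>0$, we therefore have $(1/W)'\ge\kappa a$ on all of $[-t_0,0]$. In every case $W(0)\le1/(\kappa at_0)$, so that $L(0)\ge-K/a$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fkg}}

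Given $Y$ the spins are independent, so Harris' inequality \cite{Har} applies. With Jensen's inequality,
\[
\log\PP[A_1\cap\dots\cap A_n]\ge\log\EE\prod_i\PP[A_i\mid Y]\ge\sum_i\EE\log\PP[A_i\mid Y].
\]
Lemma~\ref{lem:nash} now gives \eqref{eq:fkg}.

For \eqref{eq:mixing}, let $Pf=\EE[\EE[f\mid Y]\mid\sigma]$. This operator preserves expectations and enlarges supports by a bounded distance. It satisfies $P(fg)=Pf\cdot Pg$ when the supports of $f$ and $g$ are further apart than some constant. So, for an integer $n\ge\kappa r-K$,
\[
|\Cov(\mathbf 1_A,\mathbf 1_B)|=|\Cov(P^n\mathbf 1_A,P^n\mathbf 1_B)|\le\vartheta^{2n},
\]
by Lemma~\ref{lem:nash}. \qed

\section{The box-crossing property}\label{sec:rsw}

We work under the assumptions of Theorem~\ref{thm:rsw}, and order $\Sigma$ so that black values are larger than white ones. We use \eqref{eq:fkg} as follows: a bounded number of increasing events, each of probability bounded below, occur together with probability bounded below.

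\subsection{Clusters joining the three sides of a triangle}

Let $T_n$ be the upward equilateral triangle of side $6n$ centered at $0$. Its vertices and the midpoints of its sides are in $\TT$. Its inradius is $\sqrt3n$, and its circumradius is $2\sqrt3n$.

In any coloring of $T_n$, exactly one monochromatic cluster of $T_n$ meets all three sides; this is the game of Y \cite{KP}. When this cluster is black, which has probability $\frac12$, we call it $\cY$. A \emph{foot} is a vertex of $\cY$ on a side of the triangle, by default the base. Its position is measured from the midpoint of that side. Having a foot in a given set is an increasing event.

Let $a(n)$ be the largest integer $a$ such that, with probability at least $\frac18$, there is a foot at a position $\ge a$. By reflection symmetry, $0\le a(n)\le3n$ and
\begin{equation}\label{eq:window}
\PP\bigl[T_n\text{ has a foot in }[-a(n),a(n)]\bigr]\ge\tfrac12-2\cdot\tfrac18=\tfrac14.
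\end{equation}
Put $w(n)=2a(n)+1$, so that $1\le w(n)\le7n$. We call $n$ \emph{good} if it is a power of $2$ and $w(2n)\le4w(n)$. Let $\cA_n$ be the event that the annulus $\{10n\le|z|\le50n\}$ contains a black circuit surrounding $0$.

\begin{lem}\label{lem:glue}
There are $\kappa_1,\kappa_2>0$ such that:
\begin{itemize}
\item if $n$ is good, then $\PP[\cA_n]\ge\kappa_1$;
\item if $s$ is good, $n\ge10s$ and $a(2n)\le s$, then $\PP[\cA_n]\ge\kappa_2$.
\end{itemize}
\end{lem}

\begin{proof}
Let $R$ be the rotation by $2\pi/3$, and let $\xi\in\TT$ satisfy $n\le|\xi|\le7n$. Let $\mathbb L$ be the lattice generated by $\xi-R\xi$ and $\xi-R^2\xi$. Joining each $z\in\mathbb L$ to the three points $z+R^i\xi$ defines a honeycomb graph on $\mathbb L\cup(\mathbb L+\xi)$. Its faces have diameter at most $14n$. So it has a cycle of bounded length that surrounds $0$ and lies in $\{20n\le|z|\le34n\}$.

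Suppose that each vertex of this cycle carries a connected black set lying within distance $7n$ of it, and that consecutive sets intersect. Their union then contains a closed walk homotopic to the cycle in $\{13n\le|z|\le41n\}$, so $\cA_n$ occurs. In both cases we produce such sets with a bounded number of increasing events of probability bounded below. The conclusion then follows from \eqref{eq:fkg}.

\emph{First case.} Since $n$ is good, \eqref{eq:window} provides an integer $b$ with $|b|\le6n$ such that $T_{2n}$ has a foot in $[b-a(n),b+a(n)]$ with probability at least $\frac1{16}$. Take $\xi=b-i\sqrt3n$.

At each vertex of the cycle in $\mathbb L$, center a translate of $T_{2n}$, and require this event and its two rotations. At each vertex in $\mathbb L+\xi$, center a translate of $T_n$, and require on each side a foot at a position $\ge a(n)$ and a foot at a position $\le-a(n)$.

Consider a large and a small triangle at consecutive vertices. Up to rotation their bases lie on the same line, and a foot of the large cluster lies weakly between two feet of the small cluster. The small triangle cannot meet all three sides of the large one. So the large cluster joins its foot to the outside of the small triangle, while staying above the line. It must therefore meet a path of the small cluster joining the two feet.

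\emph{Second case.} Take $\xi=-2\sqrt3\,in$. At each vertex of the cycle in $\mathbb L$, center a translate of $T_{2n}$, and require a foot in $[-s,s]$ on each side. By \eqref{eq:window} each of these events has probability at least $\frac14$. The vertices in $\mathbb L+\xi$ are midpoints of sides. At each of them, require the translate of $\cA_s$. The cluster of an adjacent triangle has a vertex within distance $s$ of the midpoint, and another one at distance at least $3\sqrt3n>50s$. So it meets the circuit.
\end{proof}

\begin{lem}\label{lem:scales}
There is an infinite increasing sequence of good integers with bounded consecutive ratios.
\end{lem}

\begin{proof}
Since $w(8)\le56<4^3w(1)$, one of $1,2,4$ is good. Let $s$ be good, and let $N=2^ks$, where $k$ is a large constant independent of $s$.

We claim that $a(2n)>s$ for some power of two $n\in[16s,N]$. Suppose not. By Lemma~\ref{lem:glue}, $\PP[\cA_n]\ge\kappa_2$ for all these $n$. Consider the events $\cA_n$ with $n=16\cdot8^is\le N/16$, translated to the midpoint of the base of $T_{2N}$. By \eqref{eq:mixing}, the number of those that occur has variance $O(k)$, while its mean is at least $\kappa k$. For $k$ large, Chebyshev's inequality shows that one of them occurs with probability at least $\frac78$.

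By \eqref{eq:window}, with probability at least $\frac18$ one of them occurs and $T_{2N}$ also has a foot in $[-s,s]$. The circuit contains an arc inside $T_{2N}$ that joins the two halves of the base. This arc separates the foot from the other two sides, so it belongs to $\cY$. There is thus a foot at a position $\ge10s$. This gives $a(2N)>s$, a contradiction, and the claim follows.

So $w(n_0)\ge s$ for some power of two $n_0\in[32s,2^{k+1}s]$. If none of $n_0,2n_0,\dots,2^{i-1}n_0$ is good, then
\[
4^is<w(2^in_0)\le7\cdot2^{i+k+1}s,
\]
which forces $i\le k+3$. Hence there is a good integer in $[32s,2^{2k+4}s]$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rsw}}

Fix $\rho>0$ and a $\rho n\times n$ rectangle, with $n$ large. By Lemma~\ref{lem:scales} there is a good $s$ with $\kappa n\le s\le n/200$. Take the segment joining the midpoints of the two sides of length $n$, and extend it by $101s$ at both ends. Cover it by a bounded number of discs of radius $10s$, centered at vertices within distance $1$ of it. By Lemma~\ref{lem:glue} and \eqref{eq:fkg}, with probability bounded below, the translate of $\cA_s$ occurs at all these centers.

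The regions enclosed by the circuits then cover the segment. Keep only those regions that meet the segment and are maximal for inclusion. Two such regions that intersect have intersecting boundaries. So their boundaries form a connected black set, which crosses the rectangle. This is the lower bound in the box-crossing property. The upper bound follows from the lower bound for white crossings in the other direction.

By \eqref{eq:fkg}, every large annulus with a fixed ratio of radii now contains a black circuit around its center with probability bounded below. The same holds for white circuits. By \eqref{eq:mixing}, with probability bounded below there are both a black circuit in $\{n\le|z|\le2n\}$ and a white one in $\{3n\le|z|\le4n\}$. An interface loop separates them.

Finally, let $\pi_i$ be the probability that none of the annuli $\{4^l\le|z|\le2\cdot4^l\}$, $1\le l\le i$, contains a white circuit around $0$. For $i$ large, \eqref{eq:mixing} gives $\pi_i\le(1-\kappa)\pi_{i-1}+Ke^{-\kappa4^i}$. So $\pi_i$ decays exponentially in $i$. Together with the same bound for black circuits, this gives the polynomial bound on the cluster of the origin. \qed

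\appendix

\section{A comparison lemma in one dimension}

We record a standard estimate, with constants that are uniform over inhomogeneous systems. The coupling in the proof is that of \cite{BFG}.

Fix $b,c>0$. Call a probability measure $\pi$ on $\{-1,1\}^\ZZ$ \emph{regular} if flipping the spin at $x$ has Radon--Nikodym derivative $e^{\lambda_x}$, where $\lambda_x$ is continuous and $\osc_{x'}\lambda_x\le be^{-c|x-x'|}$ for all $x,x'$.

\begin{lem}\label{lem:1d}
There is a summable function $\Gamma:\ZZ\to[0,\infty)$, depending only on $b$ and $c$, such that for all regular $\pi,\pi'$ and all continuous $f$,
\[
|\pi(f)-\pi'(f)|\le\sum_{x,x'}\Gamma(x-x')\,\|\lambda_x-\lambda'_x\|_\infty\,\osc_{x'}f.
\]
In particular, the functions $\lambda_x$ determine $\pi$.
\end{lem}

\begin{proof}
First replace $\ZZ$ by a finite interval, and reveal the spins from left to right. If two pasts agree on their last $n$ sites, the two conditional laws of the future have a density ratio in $[e^{-\eta_n},e^{\eta_n}]$, where $\eta_n=Ke^{-cn}$. The next spins can thus be coupled so that they agree with probability at least $e^{-\eta_n}$.

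The length of the current run of agreements therefore dominates the Markov chain that goes from $n$ to $n+1$ with probability $e^{-\eta_n}$, and to $0$ otherwise. This chain is transient. Hence the probability $\gamma(k)$ that, started from $0$, it is at $0$ at time $k$ is summable.

The martingale increment of $f$ at site $i$ is consequently bounded by $\sum_{x\ge i}\gamma(x-i)\osc_xf$. With $\Gamma(k)=\sum_{i\ge0}\gamma(i)\gamma(i+|k|)$, this gives
\[
|\Cov_\pi(f,g)|\le\sum_{x,x'}\Gamma(x-x')\,\osc_xg\,\osc_{x'}f.
\]
Take $g=\log(\pi'/\pi)$, so that $\osc_xg=\|\lambda_x-\lambda_x'\|_\infty$. The measures proportional to $e^{tg}\pi$, $0\le t\le1$, are all regular. Integrating the covariance bound over $t$ proves the lemma on a finite interval.

On $\ZZ$, condition $\pi$ and $\pi'$ on two arbitrary configurations outside $[-L,L]$. This adds at most $Ke^{-c(L-|x|)}$ to $\|\lambda_x-\lambda'_x\|_\infty$. Letting $L\to\infty$ proves the lemma for local $f$. For continuous $f$, freeze the distant coordinates, which does not increase oscillations, and pass to the limit.
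\end{proof}

\end{document}
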